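\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\allowdisplaybreaks[2]

\newcommand{\trans}{^{\mathsf T}}
\newcommand{\ind}{\mathbf 1}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\boldsymbol d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Neyman Orthogonalized Inference for Fixed Effects Probit Models with $\log\log n$ Periods}
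\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many periods are needed to overcome the incidental parameter problem in the fixed effects probit model.
With $n$ units, $T$ periods, bounded effects, and at least one continuous regressor, the answer is of order $\log\log n$.
If $T\geq C\log\log n$, we construct an estimator of the slope that is $(nT)^{1/2}$-consistent and asymptotically normal with no asymptotic bias.
If $T\leq c\log\log n$, no estimator attains this rate uniformly.
By comparison, bias corrections of fixed order need $T$ to be a power of $n$, and an exponentially small bias calls for $T$ of order $\log n$.
The estimator uses the residual from projecting a quadratic moment function onto derivatives of the likelihood with respect to the fixed effect.
We show that exponentially many derivatives can be projected out with almost no change in the moment function, which makes the bias doubly exponentially small in $T$.
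\end{abstract}

\noindent\textit{Keywords:} Bias correction; Incidental parameter problem; Minimax lower bound; Panel data; Projection.

\section{Introduction}

The fixed effects probit model is a standard example of the incidental parameter problem of \citet{neymanscott1948}.
Each of $n$ units is observed for $T$ periods and has its own intercept, which may depend on the regressors in any way.
The intercepts are estimated from $T$ observations each, and their errors give the maximum likelihood estimator of the common slope a bias of order $T^{-1}$.
Its standard deviation is of order $(nT)^{-1/2}$, so the usual confidence intervals require $T$ to be much larger than $n$.

One line of work keeps $T$ fixed.
The maximum score method identifies the slope up to scale \citep{manski1987}, and functional differencing removes the intercepts whenever exact moment conditions exist \citep{bonhomme2012}.
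For $T=2$, \citet{chamberlain2010} showed that regular root-$n$ estimation requires logistic errors.
\citet{davezies2023} found further error distributions that allow it when $T\geq3$, but the normal is not among them.
Numerical work shows that identified sets can be very narrow even in short panels \citep{chernozhukov2013,botosaru2026}.

A second line lets $T$ grow and corrects the bias \citep{hahnnewey2004,dhaenejochmans2015}.
The moment functions of \citet{bjw2024}, which are orthogonal to any fixed order $q$, give valid inference when $n=o(T^q)$.
\citet{dhaeneweidner2023} proposed iterating a correction indefinitely, with the probit model as their leading example.
\citet{beyhum2026} developed this approach, mainly for average effects, and proved that the bias can decay exponentially in $T$.
A bound of that form makes the bias negligible once $T$ exceeds a multiple of $\log n$.
These results leave open how short the panel can be.
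In this paper, we show that the minimal length is of order $\log\log n$.

Our starting point is an observation that \citet{peng2026} made about tests of conditional tail index models.
They project their weights onto parameter derivatives to obtain orthogonality in the sense of \citet{neyman1959}.
The same projection turns out to remove any approximation bias that lies in the span of those derivatives, and this relaxes the rate condition for their tests.
We use this principle with a much larger span.
The incidental parameter bias of a moment function is its inner product with the likelihood at the unknown intercept.
Up to a small error, that likelihood lies in the span of its first $M$ derivatives at zero, whatever the intercept may be.
One projection with $M$ of order $\log(nT)$ therefore removes the bias, and no estimated intercept enters the moment function.

Projection onto higher derivatives of a likelihood is itself well established \citep{waterman1996,bjw2024}, and the notion of higher-order orthogonality is due to \citet{mackey2018}.
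As \citet{bjw2026} emphasize, a larger span also removes more information about the slope.
The question is how large $M$ can be before the information is lost.
There are only $2^T$ outcome sequences, so one cannot expect to go beyond $M=2^T$.
We find that $M$ can be as large as $e^{cT}$.

The paper has three contributions.
First, we construct a quadratic moment function that is almost unchanged when exponentially many derivatives are projected out.
The proof rests on a sampling inequality for polynomials, which exploits the fact that sums of $K$ out of $CK$ random numbers are exponentially dense \citep{lueker1998}.

Second, we prove that the resulting estimator is $(nT)^{1/2}$-consistent and asymptotically normal, with consistent standard errors, when $T\geq C\log\log n$.
To our knowledge, no earlier result gives this rate in the probit model when $T=o(\log n)$.

Third, we prove a minimax lower bound for all $n$ and $T$.
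It rules out the rate $(nT)^{1/2}$ when $T\leq c\log\log n$, so the sufficient condition is sharp up to a constant factor.

Section~\ref{sec:model} describes the model and the moment function.
Section~\ref{sec:method} defines the estimator and studies the projection.
Section~\ref{sec:theory} gives the limit distribution and the lower bound, and Section~\ref{sec:conclusion} concludes.
All proofs are in the Supplementary Material that follows.

\section{Fixed effects probit models}\label{sec:model}

\subsection{Model and assumptions}

We observe $(Y_{it},X_{it})\in\{0,1\}\times\R^d$ with
\[
Y_{it}=\ind\{\alpha_i+X_{it}\trans\theta_0+\varepsilon_{it}\geq0\},\qquad i=1,\ldots,n,\quad t=1,\ldots,T.
\]
The errors are independent standard normal variables, independent of all regressors and effects.
Write $\Phi$ and $\phi$ for their distribution function and density, and $e_1,\ldots,e_d$ for the coordinate vectors.

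\begin{assumption}\label{ass:bounded}
There is a constant $A$ such that $|\alpha_i|\leq A$ and $\|X_{it}\|\leq A$.
The parameter $\theta_0$ lies in a compact set $\Theta$ with nonempty interior, and the first coordinate $\theta_1$ is nonzero for every $\theta\in\Theta$.
\end{assumption}

\begin{assumption}\label{ass:design}
Order the pairs $(i,t)$ lexicographically.
There are $1\leq p\leq d$ and $c_0>0$ such that the conditional distribution of each $X_{it}$, given the preceding regressors, is at least $c_0$ times the uniform distribution on $[-3,3]^p\times\{0,1\}^{d-p}$.
\end{assumption}

The dependence of the effects on the regressors is unrestricted.
Assumption~\ref{ass:design} asks for one continuous regressor and allows binary regressors, serial dependence, and heterogeneity across units.
The cube is a normalization, since regressors can be rescaled and a shift is absorbed by the effects.
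Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on the constants in the assumptions and may change between occurrences.

Put
\[
\tau=4\lceil C_0\log\log(nT)\rceil,\qquad M=\lceil\log(nT)\rceil,
\]
where $C_0$ is a large constant, and suppose that $T\geq\tau$.
We cut each unit's record into segments of $\tau$ consecutive periods and discard the remainder.
This gives $N=n\lfloor T/\tau\rfloor$ segments, with $nT/2\leq N\tau\leq nT$.
Except in the lower bound, $i=1,\ldots,N$ now indexes segments, and we omit it when discussing a single segment.

For $y\in\{0,1\}^\tau$, the likelihood of a segment is
\[
f(y;\alpha,\theta)=\prod_{t=1}^\tau\Phi(\alpha+X_t\trans\theta)^{y_t}\{1-\Phi(\alpha+X_t\trans\theta)\}^{1-y_t}.
\]
We write $\E_{\alpha,\theta}\psi=\sum_y\psi(y)f(y;\alpha,\theta)$.
This is an entire function of $\alpha$, and we also use it at complex $\alpha$.

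\subsection{A moment function for the slope}

Let $Q=[-1,1]^p\times\{0\}^{d-p}$.
For $s\in\{0,e_l,e_1+e_l:1\leq l\leq d\}$, let $\lambda_s$ be the uniform distribution on $Q+s$, and define
\[
W_s(x;\theta)=-\partial_{x_1}\bigl[\{1-(x_1-s_1)^2\}e^{(x\trans\theta)^2/2}\bigr],\qquad
I_s(\alpha,\vartheta;\theta)=\int W_s(x;\theta)\Phi(\alpha+x\trans\vartheta)\,d\lambda_s(x).
\]
Then $\int W_s\,d\lambda_s=0$, and integration by parts gives
\[
I_s(\alpha,\vartheta;\theta)=\vartheta_1\int(1-x_1^2)\,e^{\{(x+s)\trans\theta\}^2/2}\,\phi\{\alpha+(x+s)\trans\vartheta\}\,d\lambda_0(x).
\]
At $\vartheta=\theta$, the integrand depends on $s$ only through the factor $e^{-\alpha s\trans\theta}$.
Hence $I_s=e^{-\alpha s\trans\theta}I_0$, and $\partial_\vartheta\log|I_s|$ equals $-(s\trans\theta)s$ plus an affine function of $s$.
It follows that, at $\vartheta=\theta$,
\begin{equation}\label{eq:identity}
I_{e_1}I_{e_l}-I_{e_1+e_l}I_0=0,\qquad
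\partial_\vartheta(I_{e_1}I_{e_l}-I_{e_1+e_l}I_0)=I_{e_1}I_{e_l}(\theta_1e_l+\theta_le_1).
\end{equation}
The first identity holds for all complex $\alpha$.
For $\alpha\in[-A,A]$ and $\theta\in\Theta$, the factor $I_{e_1}I_{e_l}$ lies in $[c,C]$.

We estimate these integrals by quadrature.
Let $D=\lceil(\log\tau)^3\rceil$.
For each $s$ and $k\in\{1,2\}$, consider the periods in the $k$th quarter of the segment with $X_t\in Q+s$.
Let $(q_t)$ be the weights on these periods of least Euclidean norm such that $\sum_tq_tP(X_t)=\int P\,d\lambda_s$ for all polynomials $P$ of degree at most $D$.
Call the segment \emph{regular} if all these weight vectors exist and satisfy $\tau\sum_tq_t^2\leq16\cdot3^d/c_0$.
On a regular segment, set
\[
\widehat I_s^{(k)}(\theta)=\sum_tq_t\Bigl\{W_s(X_t;\theta)-\sum_{t'}q_{t'}W_s(X_{t'};\theta)\Bigr\}Y_t,
\]
and otherwise set $\widehat I_s^{(k)}(\theta)=0$.
The unprojected moment function is
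\[
m(Y;\theta)=\bigl(\widehat I^{(1)}_{e_1}\widehat I^{(2)}_{e_l}-\widehat I^{(1)}_{e_1+e_l}\widehat I^{(2)}_{0}\bigr)_{l=1}^d.
\]

\begin{proposition}\label{prop:quadrature}
Suppose that Assumptions~\ref{ass:bounded} and~\ref{ass:design} hold, and let $\theta$ and $\vartheta$ range over a bounded set.

\noindent(i) Given the regressors of earlier segments, the probability that a segment is regular tends to one uniformly as $\tau\to\infty$.

\noindent(ii) On a regular segment, $\E_{\alpha,\vartheta}\widehat I_s^{(k)}(\theta)-I_s(\alpha,\vartheta;\theta)$ and its gradient in $\vartheta$ are $O(e^{-D})$, uniformly over bounded sets of complex $\alpha$.

\noindent(iii) The function $m$ and its first two derivatives in $\theta$ are bounded by $C$.
For real $\alpha$, each coordinate of $m$ has variance at most $C/\tau$ under $f(\cdot;\alpha,\vartheta)$.
\end{proposition}

Thus $m$ has a variance of the desired order and, by \eqref{eq:identity}, a nonsingular Jacobian.
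Its bias is $O(e^{-D})$.
This bound is far too large for inference, because $N$ is doubly exponential in $\tau$.

\section{Neyman-orthogonalized estimation}\label{sec:method}

\subsection{Projected moment functions}

Fix a small constant $r>0$, and let $\Theta^+$ be the closed $r$-neighborhood of $\Theta$.
For $\theta\in\Theta^+$, let $\pi(y;\theta)$ be the average of $f(y;\alpha,\vartheta)$ over $\alpha\in[-A,A]$ and $\|\vartheta-\theta\|\leq r$.
A predictive distribution of this kind is also used by \citet{dhaeneweidner2023}.
Write $\E_\pi$ for expectation under $\pi(\cdot;\theta)$, and put
\[
\dd(y;\theta)=\bigl\{\partial_\alpha^jf(y;0,\theta)/\pi(y;\theta)\bigr\}_{j=0}^{M-1}.
\]
The projected moment function is the least-squares residual
\[
m^\perp(y;\theta)=m(y;\theta)-\E_\pi(m\,\dd\trans)\{\E_\pi(\dd\,\dd\trans)\}^{+}\dd(y;\theta),
\]
where $+$ denotes the Moore--Penrose inverse.
Its normal equations read
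\begin{equation}\label{eq:normal}
\partial_\alpha^j\,\E_{\alpha,\theta}\,m^\perp(Y;\theta)\big|_{\alpha=0}=0,\qquad j=0,\ldots,M-1.
\end{equation}
Among all functions of $y$ that satisfy \eqref{eq:normal}, $m^\perp$ is the closest to $m$ in $L^2(\pi)$.
The regression has $2^\tau$ rows, which is at most a fixed power of $\log(nT)$.

\subsection{Estimator and standard errors}

Let $\widetilde\theta$ be the maximum likelihood estimator over $\Theta$, with a separate effect in $[-A,A]$ for each segment.
It serves only to localize the search.
Following Le Cam's discretization device, let $\mathcal L=\tau^{-1}(N\tau)^{-1/2}\mathbb Z^d$ and define
\[
\widehat\theta\in\operatorname*{arg\,min}_{\theta\in\mathcal L,\ \|\theta-\widetilde\theta\|\leq r/2}\Bigl\|N^{-1}\sum_{i=1}^Nm_i^\perp(\theta)\Bigr\|,
\]
where $m_i^\perp(\theta)$ and $m_i(\theta)$ are evaluated at the data of segment $i$.
For standard errors, use
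\[
\widehat J=\operatorname{diag}\Bigl\{N^{-1}\sum_{i=1}^N\widehat I^{(1)}_{i,e_1}(\widehat\theta)\widehat I^{(2)}_{i,e_l}(\widehat\theta)\Bigr\}_{l=1}^d\bigl(\widehat\theta_1\mathsf I_d+\widehat\theta e_1\trans\bigr),\qquad
\widehat V=N^{-1}\sum_{i=1}^Nm_i(\widehat\theta)m_i(\widehat\theta)\trans.
\]

\subsection{Effects of projection on the moment function}

The normal equations remove the first $M$ terms in the Taylor series of the bias.

\begin{proposition}\label{prop:bias}
Under Assumption~\ref{ass:bounded}, for every $M\geq1$ and $\theta\in\Theta^+$,
\[
\max_y\|m^\perp(y;\theta)\|\leq C^\tau,\qquad
\sup_{|\alpha|\leq A}\|\E_{\alpha,\theta}\,m^\perp(Y;\theta)\|\leq C^\tau e^{-M}.
\]
\end{proposition}

This bound would be useless if the projection annihilated $m$.
The next theorem, which is the main step of the paper, shows that it hardly changes $m$.
Let $\Delta_i(\theta)=\E_\pi\|m^\perp-m\|^2$, computed with the regressors of segment $i$.

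\begin{theorem}\label{thm:projection}
Suppose that Assumptions~\ref{ass:bounded} and~\ref{ass:design} hold and that $r$ is sufficiently small.
There are constants $c_*,C>0$ such that, whenever $\tau$ is sufficiently large and $M\leq e^{c_*\tau}$,
\[
\E\{\Delta_i(\theta)\mid\text{regressors of segments }1,\ldots,i-1\}\leq Ce^{-(\log\tau)^2}
\]
for every $i$ and every $\theta\in\Theta^+$.
\end{theorem}

With $M=\lfloor e^{c_*\tau}\rfloor$, the two results give a bias of at most $\exp(-e^{c_*\tau}/2)$ for large $\tau$.
The accompanying change in the moment function is smaller than every power of $1/\tau$.

The reason lies in the form of the normal density.
A linear combination of outcomes whose coefficients sum to zero has mean $\phi(\alpha)$ times the Laplace transform of a compactly supported function.
A product of $K$ such combinations corresponds to a convolution, located near a sum of $K$ index values $X_t\trans\theta$.
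With a continuous regressor, there are exponentially many such sums.
Section~\ref{sec:sampling} shows that the products can match exponentially many moments with controlled coefficients.

\section{Asymptotic theory}\label{sec:theory}

\subsection{Asymptotic normality}

\begin{theorem}\label{thm:normal}
Suppose that Assumptions~\ref{ass:bounded} and~\ref{ass:design} hold, that $r$ is sufficiently small, and that $C_0$ is sufficiently large.
If $n\to\infty$ and $T\geq\tau$, then
\[
\widehat\theta-\theta_0=O_p\{(nT)^{-1/2}\},\qquad
N^{1/2}\widehat V^{-1/2}\widehat J(\widehat\theta-\theta_0)\xrightarrow{d}\mathcal N(0,\mathsf I_d).
\]
Both conclusions hold along every sequence of parameters and distributions that satisfies the assumptions with the same constants.
\end{theorem}

The Wald intervals therefore have uniformly correct asymptotic coverage and length $O_p\{(nT)^{-1/2}\}$.
The number of units may be as large as $\exp(e^{cT})$, and there is no upper limit on $T$.

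\begin{remark}
Theorem~\ref{thm:normal} concerns the rate and the validity of inference.
We do not claim that $\widehat\theta$ attains the asymptotic variance of bias-corrected maximum likelihood in long panels.
The value of $C_0$ given by the proof is very large, so the theorem does not prescribe a panel length for applications.
\end{remark}

\subsection{Minimax lower bound}

\begin{assumption}\label{ass:density}
The first coordinate of $X_{it}$ has a conditional density, given its other coordinates and $X_{i1},\ldots,X_{i,t-1}$, that is bounded by a constant.
\end{assumption}

Assumptions~\ref{ass:design} and~\ref{ass:density} both hold, for example, when the regressors are independent and uniform on $[-3,3]^p\times\{0,1\}^{d-p}$.

\begin{theorem}\label{thm:lower}
Fix any distribution of the regressors that satisfies Assumptions~\ref{ass:bounded} and~\ref{ass:density}.
There is a constant $C$ such that, for all $n,T\geq1$ and every estimator $\check\theta$,
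\[
\sup\Prob\bigl\{\|\check\theta-\theta_0\|\geq e^{-CT}n^{-1/2+\exp(-CT)}\bigr\}\geq1/4.
\]
The supremum is over $\theta_0\in\Theta$ and over conditional distributions of the effects on $[-A,A]$ given the regressors.
\end{theorem}

If $CT\leq(\log\log n)/2$, the radius in Theorem~\ref{thm:lower} exceeds $(nT)^{-1/2}$ by a factor of at least $\exp\{(\log n)^{1/2}-\log\log n\}$, which diverges.
On the other hand, $T\geq\tau$ holds eventually when $T$ exceeds a large multiple of $\log\log n$.
This gives the threshold.

\begin{corollary}
Under Assumptions~\ref{ass:bounded}--\ref{ass:density}, there are constants $0<c<C$ such that the following hold as $n\to\infty$.
If $T\geq C\log\log n$, then $\widehat\theta$ is uniformly $(nT)^{1/2}$-consistent and asymptotically normal.
If $T\leq c\log\log n$, then no estimator is uniformly $(nT)^{1/2}$-consistent.
\end{corollary}

\section{Conclusion}\label{sec:conclusion}

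In the fixed effects probit model with a continuous regressor, a panel length of order $\log\log n$ is necessary and sufficient for inference on the slope at the rate $(nT)^{1/2}$.
Projection removes the bias to exponentially high order, and variation in the regressor makes the cost of this projection negligible.
The best attainable variance near the threshold remains open, as does the threshold for purely discrete regressors or other link functions.

\appendix
\section{Supplementary Material}

We use the following standard splitting device.
Suppose that each of $n'$ random variables has a conditional distribution, given its predecessors, that is at least $c$ times a probability measure $\lambda$.
On an extended probability space, each variable is a fresh draw from $\lambda$ whenever an independent coin with success probability $c$ comes up.
At least $cn'/2$ coins come up, except with probability $e^{-cn'/8}$.

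\subsection{Products of contrasts}

Fix $\theta\in\Theta^+$ and call $v_t=X_t\trans\theta$ the \emph{index} of period $t$.
Put
\[
\delta=\min\{1,\tfrac12\min_{\Theta}|\theta_1|\},\qquad h_0=\delta/128,
\]
and take $r\leq h_0/(16A)$.
Then $|\theta_1|\geq\delta$.
By Assumption~\ref{ass:design}, the conditional distribution of $v_t$ given the past is at least $c$ times the uniform distribution on $[-\delta,\delta]$.
Write $\mu_\psi(\alpha)=\E_{\alpha,\theta}\psi$.

A \emph{contrast} is a statistic $\sum_tw_tY_t$ with complex weights that sum to zero.
Define
\[
b_w(v)=e^{-v^2/2}\sum_tw_t\ind\{v<v_t\},\qquad
\nu_w=-b_w'=\sum_tw_te^{-v_t^2/2}\delta_{v_t}+v\,b_w(v)\,dv,
\]
where $\delta_v$ is the point mass at $v$.
Both are supported in the convex hull of the indices used, and $\nu_w$ has total variation at most $2\|w\|_1$.
The mean of the contrast is $\phi(\alpha)\int e^{-\alpha v}b_w(v)\,dv$.

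A \emph{$K$-product} is a product of $K$ contrasts on disjoint sets of periods, each with $\|w\|_1\leq1$.
Let $\cH_K$ be the span of the $K$-products.
For $\psi\in\cH_K$, let $\|\psi\|_K$ be the least sum of absolute coefficients in a representation of $\psi$ by $K$-products, so that $|\psi|\leq\|\psi\|_K$.
Assign to a $K$-product the convolution of its $K$ measures, and extend linearly to obtain $\nu_\psi$.
By independence of the outcomes,
\begin{equation}\label{eq:laplace}
\int e^{-\alpha v}\,d\nu_\psi(v)=\{-\alpha/\phi(\alpha)\}^K\mu_\psi(\alpha).
\end{equation}
In particular, $\nu_\psi$ is well defined and annihilates the space $\cP_K$ of polynomials of degree less than $K$.

In this subsection and the next, $K$ is sufficiently large and $H$ is any complex polynomial of degree at most $e^K$.
Define
\[
[H]_K=\sup_{\|\psi\|_K\leq1}\Bigl|\int H\,d\nu_\psi\Bigr|,\qquad
E(y,\rho)=\min_{P\in\cP_K}\max_{|v-y|\leq\rho}|H(v)-P(v)|.
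\]
For a measure or function $\sigma$, write $\widehat\sigma(\omega)=\int e^{\ii\omega u}\,d\sigma(u)$ and $\|\sigma\|_*=\int_\R|\widehat\sigma(\omega)|(1+|\omega|)^{-2}\,d\omega$.

We use two classical inequalities for a polynomial of degree $k$ that is bounded by one on an interval of length $\ell$.
Its derivative there is at most $2k^2/\ell$ (Markov).
On the concentric interval of length $b\ell$, with $b\geq1$, it is at most $(2b)^k$ (Chebyshev).

\begin{lemma}\label{lem:poly}
There is an absolute constant $C$ such that the following hold for $y\in\R$ and $h>0$.

\noindent(i) If $1\leq\rho\leq2K$ and a finite measure $\sigma$ on $[-\rho,\rho]$ annihilates $\cP_K$, then
\[
\Bigl|\int H(y+hu)\,d\sigma(u)\Bigr|\leq C^K\|\sigma\|_*E(y,2\rho h).
\]

\noindent(ii) $E(y,5Kh)\leq C^K\max_{|y'-y|\leq5Kh}E(y',Kh/2)$.
\end{lemma}

\begin{proof}
We may take $y=0$ and $h=1$.
For (i), subtract from $H$ its best approximation on $[-2\rho,2\rho]$.
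Multiply the result by a smooth cutoff that equals one on $[-\rho,\rho]$ and is supported in $[-2\rho,2\rho]$.
By Markov's inequality, the product and its second derivative have $L^1$ norm at most $CKe^{4K}E(0,2\rho)$.
Its Fourier transform is thus at most $C^KE(0,2\rho)(1+|\omega|)^{-2}$, and Fourier inversion gives (i).

For (ii), use the 21 intervals of length $K$ centered at $jK/2$, $|j|\leq10$.
Best approximations on neighboring intervals differ by at most twice the maximum in (ii) on an overlap of length $K/2$.
Their difference lies in $\cP_K$, so Chebyshev's inequality extends this bound to $[-5K,5K]$ at the cost of a factor $C^K$.
Summing the differences gives (ii).
\end{proof}

\subsection{A sampling inequality}\label{sec:sampling}

In this subsection, there are $n'$ periods whose indices are independent and uniform on $[-\delta,\delta]$, and $[H]_K$ is formed from these periods.
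Let $B$ be fixed and $n'/K$ sufficiently large.
By Chernoff's bound, except with probability $e^{-3K}$,
\begin{equation}\label{eq:counts}
\text{every subinterval of $[-\delta,\delta]$ of length $h_0/8$ contains at least $3BK$ indices.}
\end{equation}

\begin{lemma}\label{lem:local}
For every $\epsilon\in(0,1)$ there is $C_\epsilon$ such that, if $n'\geq C_\epsilon K$, then with probability at least $1-e^{-2K}$,
\[
E(y,Kh)\leq C_\epsilon^K[H]_K+\epsilon^KE(y,5Kh)
\]
for all $H$, all $|y|\leq\delta K/4$, and all $h\in\{h_0,h_0/2,h_0/4,\ldots\}$ with $h\geq2\delta/K$.
\end{lemma}

\begin{proof}
Fix a probability density $g\in C_c^\infty(-1/2,1/2)$.
We choose in turn a large $R$ such that $\widehat g$ has no zero on $|\zeta|=R$, a small $\eta<1/R$, and a large integer $B$.
In this proof, $C$ does not depend on $R$, $\eta$, or $B$, and $C_R$ depends only on $R$.

\emph{Step 1: Blocks.}
Fix $h$, and divide each of $[-\delta,-\delta/2]$ and $[\delta/2,\delta]$ into cells of length $2h$.
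Each side has at most $K/8$ cells.
By \eqref{eq:counts}, we can form $2K$ disjoint blocks of $B$ periods on each side, each block lying in one cell, using only the cell memberships.
In a cell with center $z$, use the coordinate $u=(v-z)/h\in U=[-1,1]$.
Given the memberships, the coordinates $u_t$ are independent and uniform.

Let $\|\kappa\|_{\rm BL}$ be the sum of the supremum norm and the Lipschitz constant of $\kappa$.
Call a block \emph{good at} $\xi\in\R$ if, for every Lipschitz $\kappa$,
\begin{equation}\label{eq:good}
\Bigl|\frac2B\sum_te^{\ii\xi u_t}\kappa(u_t)-\int_Ue^{\ii\xi u}\kappa(u)\,du\Bigr|\leq\eta\|\kappa\|_{\rm BL}.
\end{equation}
The unit ball of $\|\cdot\|_{\rm BL}$ is totally bounded in the supremum norm.
A variance bound therefore shows that \eqref{eq:good}, with $\eta/2$ in place of $\eta$, fails with probability at most $p_B$, where $p_B\to0$ as $B\to\infty$ and $p_B$ does not depend on $\xi$.
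Moving $\xi$ by $\eta/8$ changes the left side by at most $\eta\|\kappa\|_{\rm BL}/2$.
By a union bound, except with probability $CKR^K\eta^{-1}2^{4K}p_B^{K/2}$,
\begin{equation}\label{eq:fewbad}
\text{for every $h$ and every $|\xi|\leq R^K$, at most $K/2$ blocks fail to be good at $\xi$.}
\end{equation}
For large $B$, the exceptional probability is below $e^{-3K}$.

Fix $|y|\leq\delta K/2$ and a real frequency $|a|\leq R^{K/4}$.
Each side has $K$ blocks that are good at both $0$ and $-a$.
Start with those on the left and exchange them one at a time for those on the right.
The sum of the cell centers moves from below $-\delta K/2$ to above $\delta K/2$ in steps of at most $2\delta$.
Some choice of $K$ blocks therefore has a sum within $\delta\leq Kh/2$ of $y$.
Shift the origins of their coordinates by a common amount, so that the origins sum to $y$.
Then $[-1/2,1/2]\subset U\subset[-3/2,3/2]$, and goodness is unaffected.

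\emph{Step 2: One block.}
Write $\varrho(u)$ for $e^{-v^2/2}$ in the coordinate of a chosen block.
For $f\in C_c^\infty(-1/2,1/2)$, let $\|f\|$ be its $C^2$ norm and put $\kappa=\ii af/\varrho-(f/\varrho)'$.
Then
\[
e^{-\ii au}\kappa=-(e^{-\ii au}f/\varrho)',\qquad \|\kappa\|_{\rm BL}\leq C(1+|a|)\|f\|.
\]
Let $\bar\kappa$ be the block average of $e^{-\ii au_t}\kappa(u_t)$.
Goodness at $-a$ gives $|\bar\kappa|\leq\eta\|\kappa\|_{\rm BL}$.
The weights $w_t=(2/B)\{e^{-\ii au_t}\kappa(u_t)-\bar\kappa\}$ define a contrast with $\|w\|_1\leq C(1+|a|)\|f\|$.
Let $\beta(u)$ be $b_w$ in the coordinate $u$, and define the linear map $\cT f(\zeta)=\widehat\beta(a+\zeta)$.
With $\omega=a+\zeta$, the image of $\nu_w$ in this coordinate has Fourier transform $\ii\omega\cT f(\zeta)$.
We claim that
\begin{align}
|\omega\cT f(\zeta)|&\leq C(1+|a|)\|f\|&&\text{for real }\zeta,\label{eq:T1}\\
|\omega\{\cT f(\zeta)-\widehat f(\zeta)\}|&\leq C\eta(1+|a|)\|f\|&&\text{for real $\zeta$ at which the block is good},\label{eq:T2}\\
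|\cT f(\zeta)-\widehat f(\zeta)|&\leq C_R\eta\|f\|&&\text{for complex }|\zeta|\leq R.\label{eq:T3}
\end{align}

The first bound follows from the total variation of $\nu_w$.
For the others, consider the measure $\varsigma=\sum_tw_t\delta_{u_t}-e^{-\ii au}\kappa\,du$.
It has total mass zero, and $\beta(u)-e^{-\ii au}f(u)=\varrho(u)\varsigma\{(u,\infty)\}$.
Fubini's theorem and integration by parts give
\[
\ii\omega\{\cT f(\zeta)-\widehat f(\zeta)\}=\int\Bigl\{e^{\ii\omega x}\varrho(x)-\int_0^xe^{\ii\omega u}\varrho'(u)\,du\Bigr\}\,d\varsigma(x).
\]
For real $\zeta$, the part of $\varsigma$ that involves $\bar\kappa$ contributes at most $C\eta\|\kappa\|_{\rm BL}$.
For the rest, apply goodness at $\zeta$ to the first term in braces.
Apply goodness at $-a$ to the second term, whose BL norm is at most $C$.
This proves \eqref{eq:T2}.

For complex $|\zeta|\leq3R$, treat the first term by goodness at $0$, with test function $e^{\ii\zeta x}\varrho\kappa$.
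The last display is then at most $C_R\eta(1+|a|)\|f\|$.
If $|a|\geq2R$, divide by $|\omega|\geq|a|/2$ on $|\zeta|\leq R$.
Otherwise, divide by $|\omega|\geq R$ on $|\zeta|=3R$ and use the maximum principle.
This proves \eqref{eq:T3}.

Let $g_0=g$ and $g_1=\ii g'/R$, so that $\widehat g_1(\zeta)=\zeta\widehat g(\zeta)/R$.
Consider the finitely many zeros of $\widehat g_1$ in $|\zeta|<R$, with multiplicity.
The corresponding Hermite interpolation data of $\widehat f$ are linearly independent functionals of $f$, because the functions $u^je^{\ii\zeta u}$ are linearly independent.
These data therefore define an isomorphism on some finite-dimensional space of functions $f$ that depends only on $R$.
By \eqref{eq:T3} and Cauchy's estimates, for small $\eta$ the data of $\cT f$ also define an isomorphism on this space, with inverse bounded by $C_R$.

Hence, for $k=0,1$, there is $f_k$ with $\|f_k-g_k\|\leq C_R\eta$ such that $\cT f_k$ and $\widehat g_k$ have the same data.
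The ratio $\cT f_k/\widehat g_k$ is analytic on $|\zeta|\leq R$.
For small $\eta$, the maximum principle gives
\begin{equation}\label{eq:ratio}
|\cT f_k/\widehat g_k-1|\leq1/3\quad\text{on }|\zeta|\leq R,\qquad \|f_k\|\leq C.
\end{equation}

\emph{Step 3: Products.}
Write $\gamma_j^k$ for $\cT f_k$ in the $j$th chosen block.
We correct the errors in \eqref{eq:ratio} by a recursion of Newton interpolation type.
On $|\zeta|\leq R$, define
\[
F_0=\widehat g^{\,K}\Big/\prod_{j=1}^K\gamma_j^0,\qquad F_j=\{F_{j-1}-F_{j-1}(0)\}\,\gamma_j^0/\gamma_j^1,\quad j=1,\ldots,K.
\]
The ratio $\gamma_j^0/\gamma_j^1$ has only a simple pole at zero and has modulus at most two on the boundary circle.
Thus each $F_j$ is analytic and $|F_j|\leq4^j(3/2)^K\leq6^K$.
Unwinding the recursion gives
\begin{equation}\label{eq:newton}
\widehat g^{\,K}=\sum_{j=0}^{K-1}F_j(0)\,\gamma_1^1\cdots\gamma_j^1\,\gamma_{j+1}^0\cdots\gamma_K^0+F_K\,\gamma_1^1\cdots\gamma_K^1.
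\end{equation}

Let $G$ be the $K$-fold convolution of $g$, and put
\[
\sigma_a=(1+|a|)^{-K}(-d/du)^K\{G(u)e^{-\ii au}\},\qquad Z(y,a)=\int H(y+hu)\sigma_a(u)\,du.
\]
Multiply \eqref{eq:newton} by $\{\ii\omega/(1+|a|)\}^K$.
The left side becomes $\widehat\sigma_a(\omega)$.
The sum on the right becomes the Fourier transform of a measure $\sigma_a'$ on $[-3K/2,3K/2]$.
In the coordinate $v=y+hu$, this measure is $\nu_\psi$ for some $\psi$ with $\|\psi\|_K\leq C^K$.

We compare the two transforms for real $\omega$, using $|\omega|/(1+|a|)\leq1+|\zeta|$ and $|\widehat f(\zeta)|\leq C\|f\|(1+|\zeta|)^{-2}$.
For $|\zeta|\leq R$, their difference comes from the last term of \eqref{eq:newton} and is at most $(C/R)^K$ by \eqref{eq:ratio}.
Suppose that $|\zeta|>R$ and $|\omega|\leq R^{K/2}$.
Then $|\widehat\sigma_a|\leq(C/R)^K$.
Each factor $|\omega\gamma_j^k|/(1+|a|)$ is at most $C$ by \eqref{eq:T1}, and in at least $K/2$ blocks it is at most $C/R$ by \eqref{eq:fewbad} and \eqref{eq:T2}.
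So $|\widehat\sigma_a'|\leq C^KR^{-K/2}$.
For $|\omega|>R^{K/2}$, both transforms are at most $C^K$.

Altogether, $\|\sigma_a-\sigma_a'\|_*\leq C^KR^{-K/2}$.
Both measures annihilate $\cP_K$, so Lemma~\ref{lem:poly}(i) gives
\[
|Z(y,a)|\leq C^K[H]_K+C^KR^{-K/2}E(y,3Kh),\qquad |a|\leq R^{K/4}.
\]
For every real $a$, we also have $|\widehat\sigma_a(\omega)|\leq C^K(1+|\omega-a|)^{-K}$.
Hence $\|\sigma_a\|_*\leq C^K(1+|a|)^{-2}$ and $|Z(y,a)|\leq C^K(1+|a|)^{-2}E(y,3Kh)$.
Combining the two bounds, for $|y|\leq\delta K/2$,
\begin{equation}\label{eq:Z}
\int_\R|Z(y,a)|\,da\leq(CR)^K[H]_K+C^KR^{-K/4}E(y,3Kh).
\end{equation}

\emph{Step 4: Reconstruction.}
By duality, $E(y,Kh)$ is the supremum of $|\int H(y+hu)\,d\sigma(u)|$ over measures on $[-K,K]$ that annihilate $\cP_K$ and have total variation at most one.
Such a measure equals $(-d/du)^Ks$ for a function $s$ supported in $[-K,K]$.
Taylor's theorem gives $|\widehat\sigma(\omega)|\leq\min\{1,(K|\omega|)^K/K!\}$, so $|\widehat s(\omega)|\leq(2e)^K(1+|\omega|)^{-K}$.

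Let $s_x(u)=s(x+u)G(u)$, which vanishes for $|x|>3K/2$.
Then
\[
|\widehat s_x(a)|\leq\int|\widehat s(\omega)|\,|\widehat g(a-\omega)|^K\,d\omega\leq C^K(1+|a|)^{-K}.
\]
Fourier inversion of $s_x$ gives the usual short-time inversion formula \citep{grochenig2001},
\[
s(u)=\frac1{2\pi\|G\|_2^2}\iint\widehat s_x(a)\,G(u-x)e^{-\ii a(u-x)}\,da\,dx,
\]
where $\|G\|_2^2\geq1/K$.
Integrating against the $K$th derivative of $u\mapsto H(y+hu)$ yields
\[
E(y,Kh)\leq C^K\sup_{|x|\leq3K/2}\int|Z(y+hx,a)|\,da.
\]
For $|y|\leq\delta K/4$, the bound \eqref{eq:Z} applies at $y+hx$, and $E(y+hx,3Kh)\leq E(y,5Kh)$.
Choosing $R$ so that $CR^{-1/4}\leq\epsilon$ completes the proof.
\end{proof}

The next lemma is a version of the subset-sum theorem of \citet{lueker1998} with a fixed number of summands.
Its proof follows his idea of tracking the measure of the set already covered.

\begin{lemma}\label{lem:subset}
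If $n'\geq CK$, then the following holds with probability at least $1-e^{-2K}$.
For every $|y|\leq\delta K/4$, there are $K$ distinct periods whose indices lie in $[-\delta/2,\delta/2]$ and have a sum within $e^{-4K}$ of $y$.
\end{lemma}

\begin{proof}
Fix $z\in(h_0/K)\mathbb Z$ with $|z|\leq\delta/3$.
By \eqref{eq:counts}, we can form $2K$ blocks of $B$ indices in $[z-h_0,z+h_0]$.
The variables $u_t=2(v_t-z)/h_0$ are independent and uniform on $[-2,2]$.

Given a set $\mathcal A\subset[-1,1]$ of positive measure, build $\mathcal A'=[-1,1]\cap\bigcup_t(\mathcal A+u_t)$ from one block, one translate at a time.
While the union has measure below $7/4$, the next translate adds at most $|\mathcal A|$, and at least $|\mathcal A|/16$ in expectation.
It thus adds at least $|\mathcal A|/32$ with probability at least $1/32$.
Call the block successful if $|\mathcal A'|\geq\min(e^9|\mathcal A|,7/4)$.
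The probability of failure is at most some $p_B'$, where $p_B'\to0$ as $B\to\infty$, uniformly in $\mathcal A$.

Start from $\mathcal A=[-e^{-4K},e^{-4K}]$.
Replace $\mathcal A$ by $\mathcal A'$ at each successful block, and skip the other blocks.
After $\lfloor K/2\rfloor$ successes, restart from the initial interval and continue for $\lceil K/2\rceil$ further successes.
The $2K$ blocks suffice except with probability $4^K(p_B')^K$.

The two final sets $\mathcal A_1$ and $\mathcal A_2$ have measure at least $7/4$.
For $|x|\leq1$, the sets $\mathcal A_1$ and $x-\mathcal A_2$ lie in an interval of length three, so they intersect.
Thus $x$ is within $2e^{-4K}$ of a sum of $K$ of the $u_t$.
This proves the claim for $|y-Kz|\leq h_0/2$.
Take $B$ large and a union bound over the $O(K)$ values of $z$.
\end{proof}

\begin{lemma}[Sampling inequality]\label{lem:sampling}
If $n'\geq CK$, then with probability at least $1-e^{-K}$, every polynomial $H$ of degree at most $e^K$ satisfies $E(0,Kh_0)\leq C^K[H]_K$.
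\end{lemma}

\begin{proof}
We work on the events of \eqref{eq:counts} and Lemmas~\ref{lem:local} and~\ref{lem:subset}.
We first show that
\begin{equation}\label{eq:growth}
E(0,\delta K/4)\leq e^{21K^2}\{E(0,Kh_0)+[H]_K\}.
\end{equation}
After subtracting an element of $\cP_K$, we may assume that $|H|\leq E(0,Kh_0)$ on $[-Kh_0,Kh_0]$.
Let $y_*$ maximize $e^{-20Ky}|H(y)|$ over $[-Kh_0,\delta K/4]$.
On this interval, $|H|\leq e^{20K^2}|H(y_*)|$.
If $y_*\leq Kh_0$, then $|H(y_*)|\leq E(0,Kh_0)$.

Suppose that $y_*>Kh_0$.
By Lemma~\ref{lem:subset}, some $K$ periods have indices with sum $y\in[y_*-2e^{-4K},y_*]$.
By \eqref{eq:counts}, we can pair each such period $t$ with a further period $t'$ with $v_t-v_{t'}\in[h_0/2,h_0]$, all $2K$ periods being distinct.
The measure of $Y_t-Y_{t'}$ is $e^{-v_t^2/2}(\delta_{v_t}+\varsigma_t)$, where $\varsigma_t$ is supported in $[v_{t'},v_t]$ and
\[
\int e^{20K(v-v_t)}\,d|\varsigma_t|(v)\leq2\{e^{-10Kh_0}+(20K)^{-1}\}\leq(5K)^{-1}.
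\]
The measure of the product of the $K$ differences is therefore $b(\delta_y+\varsigma)$.
Here $b\geq e^{-K/2}$, the measure $\varsigma$ is supported in $[y-Kh_0,y]$, and $\int e^{20K(v-y)}\,d|\varsigma|\leq e^{1/5}-1<1/4$.

The choice of $y_*$ gives $|\int H\,d\varsigma|\leq|H(y_*)|/4$.
Markov's inequality on $[y_*-1,y_*]$ gives $|H(y)-H(y_*)|\leq4e^{-2K}|H(y_*)|$.
Thus $e^{-K/2}|H(y_*)|/2\leq2^K[H]_K$.
The reflected argument treats $[-\delta K/4,Kh_0]$, and \eqref{eq:growth} follows.

Next, let $h_{\min}<4\delta/K$ be the smallest scale in Lemma~\ref{lem:local}, and put $h_j=\max(2^{-j}h_0,h_{\min})$.
Lemmas~\ref{lem:local} and~\ref{lem:poly}(ii) give, for $|y|\leq\delta K/4$,
\[
E(y,Kh_j)\leq C_\epsilon^K[H]_K+(C\epsilon)^K\max_{|y'-y|\leq5Kh_j}E(y',Kh_{j+1}).
\]
Start at $y=0$ and iterate $\lfloor K/200\rfloor$ times.
The centers move by at most $10Kh_0+\delta K/10$ in total, so all intervals stay within $[-\delta K/4,\delta K/4]$.
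For a sufficiently small fixed $\epsilon$, we obtain
\[
E(0,Kh_0)\leq2C_\epsilon^K[H]_K+e^{-22K^2}E(0,\delta K/4).
\]
Substituting \eqref{eq:growth} and rearranging proves the lemma.
\end{proof}

\subsection{Proofs for Sections~\ref{sec:model} and~\ref{sec:method}}

\begin{proof}[Proof of Proposition~\ref{prop:quadrature}]
Fix $s$ and a quarter.
By splitting, with probability tending to one the quarter contains $n'\geq c_03^{-d}\tau/8$ independent draws from $\lambda_s$.
Let $\boldsymbol p$ be the vector of orthonormal product Legendre polynomials of degree at most $D$.
Its dimension and its supremum on $Q+s$ are bounded by powers of $D$.
By Hoeffding's inequality, the empirical Gram matrix $\Gamma$ of these draws has smallest eigenvalue at least $1/2$ with probability tending to one.
The weights $q_t=\boldsymbol p(X_t)\trans\Gamma^{-1}\int\boldsymbol p\,d\lambda_s/n'$ are then exact and satisfy $\sum_tq_t^2\leq2/n'$.
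This proves (i).

On a regular segment, $\sum_t|q_t|\leq C$.
The functions $W_s(x;\theta)$, $W_s(x;\theta)\Phi(\alpha+x\trans\vartheta)$, and the gradient of the latter in $\vartheta$ are entire in $x$.
On $Q+s$, they are uniformly within $O(e^{-D})$ of their Taylor polynomials of degree $D$.
Together with $\int W_s\,d\lambda_s=0$, this gives (ii).
Each $\widehat I_s^{(k)}$ is bounded, has bounded derivatives in $\theta$, and has variance at most $C\sum_tq_t^2\leq C/\tau$.
This gives (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bias}]
We have $\E_\pi\|m^\perp\|^2\leq\E_\pi\|m\|^2\leq C$ and $\pi(y;\theta)\geq c^\tau$, so $\|m^\perp\|\leq C^\tau$.
Hence $\E_{\alpha,\theta}m^\perp$ is bounded by $C^\tau$ on the complex disc $|\alpha|\leq eA$.
By \eqref{eq:normal}, it vanishes to order $M$ at zero.
The Schwarz lemma gives the result.
\end{proof}

The next lemma turns an exponentially small bias into a zero of exponentially high order.
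Call a distribution of the outcomes \emph{admissible} if they are independent with means $\Phi(\alpha+v_t+\epsilon_t)$, where $\alpha\in[-A,A]$ and $|\epsilon_t|\leq h_0/16$.
By the choice of $r$, the distribution $\pi(\cdot;\theta)$ is a mixture of admissible distributions.

\begin{lemma}\label{lem:amplify}
There are constants $C_1$, $\Omega$, and $\Lambda$ such that the following holds for large $k$.
Reserve at least $C_1k$ periods whose indices are independent and uniform on $[-\delta,\delta]$.
With probability at least $1-3e^{-k}$, these indices have the following property.
Let $\psi=\sum_{1\leq j\leq\sqrt k}\psi_j$, with $\psi_j\in\cH_j$ formed from other periods, and suppose that
\[
\sum_j\|\psi_j\|_j\leq2^k,\qquad \max_j\sup_{\alpha\in\mathbb C,\,|\alpha|\leq\Omega}|\mu_{\psi_j}(\alpha)|\leq e^{-\Lambda k}.
\]
Then there is $\psi'=\sum_{K\leq C_1k}\psi_K'$, with $\psi_K'\in\cH_K$ formed from the periods of $\psi$ and the reserved periods, such that

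\noindent(i) $\sum_K\|\psi_K'\|_K\leq C_1^k$;

\noindent(ii) each $\mu_{\psi_K'}$ vanishes at zero to order at least $2^k$;

\noindent(iii) $\|\psi'-\psi\|_{L^2}\leq e^{-k}$ under every admissible distribution.
\end{lemma}

\begin{proof}
We multiply $\psi$ by a statistic $\chi$ that is close to one and has only terms of high degree, and then correct each degree separately.
Let $k'=C_2k$, where $C_2$ is a large integer.
From the reserved periods, form contrasts $L_1,\ldots,L_{k'}$ on disjoint sets.
Each is the average of $B$ outcomes with indices in $[h_0/8,h_0/4]$ minus the average of $B$ outcomes with indices in $[-h_0/4,-h_0/8]$.
If $C_1$ is large enough, this is possible except with probability $e^{-k}$.
Under an admissible distribution, $L_j$ has mean $\ell_j\in[c,1]$ and variance at most $1/(2B)$.
Put
\[
\chi=\sum_{S\subset\{1,\ldots,k'\},\,|S|\geq k}\ \prod_{j\in S}L_j\prod_{j\notin S}(1-L_j).
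\]

Then $1-\chi$ is the sum of the coefficients of $z^0,\ldots,z^{k-1}$ in $\prod_j(1-L_j+zL_j)$.
For $|z|=1/2$ and all large $B$,
\[
\E|1-L_j+zL_j|^2\leq(1-\ell_j/2)^2+2/B\leq1-c/2.
\]
Cauchy's formula and independence give $\|1-\chi\|_{L^2}\leq2^k(1-c/2)^{k'/2}$.
Since $|\psi|\leq2^k$, we can fix $C_2$, independently of $B$, so that $\|\psi\chi-\psi\|_{L^2}\leq e^{-k}/2$.
Below, $C$ does not depend on $B$, $\Omega$, or $\Lambda$.

Expanding gives $\chi=\sum_{|S|\geq k}a_S\prod_{j\in S}L_j$ with $|a_S|\leq2^{k'}$.
Hence $\psi\chi=\sum_{k<K\leq2k'}\varphi_K$, where $\varphi_K\in\cH_K$ and $\sum_K\|\varphi_K\|_K\leq C^k$.
The measure $\nu_{\varphi_K}$ is supported in $|v|\leq Kh_0/4+C\sqrt k\leq Kh_0/2$.

We now bound $\|\nu_{\varphi_K}\|_*$.
Given which indices fall in the two intervals, the measures $\nu_{L_j}$ are independent.
Each is an average of $B$ independent measures of bounded total variation, whose expectation has a density of bounded variation.
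Taking expectations over the indices, we get $\E|\widehat\nu_{L_j}(\omega)|\leq\epsilon_1:=C(\Omega^{-1}+B^{-1/2})$ for $|\omega|>\Omega$.
We may assume that $\epsilon_1\leq1$.
Therefore, except with probability $e^{-k}$,
\[
\sum_{|S|\geq k}\int_{|\omega|>\Omega}\prod_{j\in S}|\widehat\nu_{L_j}(\omega)|\,(1+|\omega|)^{-2}\,d\omega\leq(C\epsilon_1)^k.
\]
For all real $\omega$, we have $|\widehat\nu_{\psi_j}(\omega)|\leq2^{j+k}$ and $|\widehat\nu_{L_j}(\omega)|\leq4$.
For $|\omega|\leq\Omega$, equation \eqref{eq:laplace} and $|\omega/\phi(\ii\omega)|\leq2$ give $|\widehat\nu_{\psi_j}(\omega)|\leq2^je^{-\Lambda k}$.
It follows that $\|\nu_{\varphi_K}\|_*\leq C^k(e^{-\Lambda k}+\epsilon_1^k)$.

Apply Lemma~\ref{lem:sampling} to the reserved periods for every $k<K\leq2k'$.
The total exceptional probability is at most $e^{-k}$.
Together with Lemma~\ref{lem:poly}(i), it gives, for all $H$ of degree at most $e^K$,
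\[
\Bigl|\int H\,d\nu_{\varphi_K}\Bigr|\leq C^k(e^{-\Lambda k}+\epsilon_1^k)[H]_K\leq e^{-2k}[H]_K,
\]
once $\Lambda$, $\Omega$, and $B$ are fixed sufficiently large.

Consider the vectors of moments up to order $e^K$ of the measures $\nu_\xi$, where $\xi\in\cH_K$ is formed from the reserved periods and $\|\xi\|_K\leq e^{-2k}$.
They form a compact, convex, balanced set.
By the last display and the separation theorem, this set contains the moment vector of $\nu_{\varphi_K}$.
Let $\xi_K$ attain it, and put $\psi_K'=\varphi_K-\xi_K$.
By \eqref{eq:laplace}, $\mu_{\psi_K'}$ vanishes at zero to order at least $e^K-K\geq2^k$.
Finally, $\sum_K\|\xi_K\|_K\leq2k'e^{-2k}\leq e^{-k}/2$, which gives (i) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:projection}]
We always have $\Delta_i(\theta)\leq C$, and $\Delta_i(\theta)=0$ if the segment is not regular.
Let $k_1=\lceil(\log\tau)^2\rceil$ and $k_2=\lfloor c\tau\rfloor$, with $c$ small.
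By splitting, the third and fourth quarters supply the reserved periods for Lemma~\ref{lem:amplify} with $k=k_1$ and $k=k_2$, respectively.
Both sets have the stated property except with conditional probability $Ce^{-k_1}$.
Suppose that they do and that the segment is regular.

Let $\psi$ be a coordinate of $m$.
It belongs to $\cH_2$, uses only the first two quarters, and has $\|\psi\|_2\leq C$.
By \eqref{eq:identity} and Proposition~\ref{prop:quadrature}(ii), $|\mu_\psi|\leq Ce^{-D}\leq e^{-\Lambda k_1}$ on $|\alpha|\leq\Omega$.
Lemma~\ref{lem:amplify} with $k=k_1$ gives a statistic $\psi'$.

The components of $\psi'$ have degree at most $C_1k_1\leq\sqrt{k_2}$ and total norm at most $C_1^{k_1}\leq2^{k_2}$.
Their means are bounded by $C^{k_1}$ on $|\alpha|\leq2\Omega$.
By the Schwarz lemma, these means are at most $C^{k_1}2^{-2^{k_1}}\leq e^{-\Lambda k_2}$ on $|\alpha|\leq\Omega$.
Lemma~\ref{lem:amplify} therefore applies to $\psi'$ with $k=k_2$.

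We obtain $\psi''$ with $\|\psi''-\psi\|_{L^2(\pi)}\leq2e^{-k_1}$ whose mean vanishes at zero to order $2^{k_2}$.
For small $c_*$, we have $2^{k_2}\geq M$, so the real part of $\psi''$ satisfies \eqref{eq:normal}.
As $m^\perp$ is the closest function to $m$ with this property, $\Delta_i(\theta)\leq4d\,e^{-2k_1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:normal}}

Choose $C_0$ so that $M\leq e^{c_*\tau}$.
Note that $C^\tau=o(N^\epsilon)$ for all fixed $C$ and $\epsilon>0$.
The set $\mathcal L\cap\Theta^+$ has polynomially many points in $N$.
Proposition~\ref{prop:quadrature}(i), Theorem~\ref{thm:projection}, and the Azuma--Hoeffding inequality show that, with probability tending to one, at least half of the segments are regular and
\begin{equation}\label{eq:average}
\max_{\theta\in\mathcal L\cap\Theta^+}N^{-1}\sum_i\Delta_i(\theta)\leq\tau^{-d-6}.
\end{equation}
We condition on regressors for which this holds and on the effects.
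The segments are then independent.

\emph{Step 1: The preliminary estimator.}
Let $\zeta_{it}=\widetilde\alpha_i-\alpha_i+X_{it}\trans(\widetilde\theta-\theta_0)$ be the error in the fitted linear predictor.
Let $s_{it}$ be the score of observation $(i,t)$ with respect to this predictor at the truth.
The scores are bounded, independent, and centered.
The probit log likelihood is strongly concave in the predictor on bounded sets, so
\[
c\sum_{i,t}\zeta_{it}^2\leq\sum_{i,t}s_{it}\zeta_{it}\leq C\sum_i\Bigl\|\sum_ts_{it}(1,X_{it}\trans)\Bigr\|=O_p(N\tau^{1/2}).
\]
On a regular segment, apply the quadrature rules for $s=e_l$ and $s=0$ to $\zeta_{it}$.
Their difference is the $l$th coordinate of $\widetilde\theta-\theta_0$.
By the Cauchy--Schwarz inequality, $\sum_t\zeta_{it}^2\geq c\tau\|\widetilde\theta-\theta_0\|^2$.
Thus $\widetilde\theta-\theta_0=O_p(\tau^{-1/4})$, and we may assume that $\|\widetilde\theta-\theta_0\|\leq r/4$.

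\emph{Step 2: The mean.}
For a regular segment, let $J_i=\operatorname{diag}(I_{e_1}I_{e_l})_{l=1}^d(\theta_{0,1}\mathsf I_d+\theta_0e_1\trans)$, with the integrals evaluated at $(\alpha_i,\theta_0;\theta_0)$.
Otherwise let $J_i=0$.
The second factor is triangular and invertible.
Hence the smallest singular values of $J_N=N^{-1}\sum_iJ_i$ and of each nonzero $J_i$ are at least $c$.
By \eqref{eq:identity} and Proposition~\ref{prop:quadrature},
\[
(\E_{\alpha_i,\theta_0}-\E_{\alpha_i,\theta})m_i(\theta)=-J_i(\theta-\theta_0)+O(\|\theta-\theta_0\|^2+e^{-D}\|\theta-\theta_0\|).
\]
These constants do not depend on $r$.

Let $\theta\in\mathcal L$ with $\|\theta-\theta_0\|\leq r$, and let $\vartheta$ lie between $\theta$ and $\theta_0$.
The function $\log f$ is $C\tau$-Lipschitz in its parameters.
Averaging over a neighborhood of radius $1/\tau$ gives $f(y;\alpha_i,\vartheta)\leq C\tau^{d+1}\pi(y;\theta)$.
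By \eqref{eq:average},
\begin{equation}\label{eq:second}
N^{-1}\sum_i\E_{\alpha_i,\vartheta}\|m_i^\perp(\theta)-m_i(\theta)\|^2\leq C\tau^{-5}.
\end{equation}
The score for $\vartheta$ is bounded by $C\tau$.
So the derivative in $\vartheta$ of $N^{-1}\sum_i\E_{\alpha_i,\vartheta}\{m_i^\perp(\theta)-m_i(\theta)\}$ is $O(\tau^{-3/2})$.
Proposition~\ref{prop:bias} bounds $\E_{\alpha_i,\theta}m_i^\perp(\theta)$ by $C^\tau/(nT)$.
Writing $a(\theta)=\|\theta-\theta_0\|+(N\tau)^{-1/2}$, we conclude that, uniformly in $\theta$,
\[
N^{-1}\sum_i\E_{\alpha_i,\theta_0}m_i^\perp(\theta)=-J_N(\theta-\theta_0)+O(\|\theta-\theta_0\|^2)+o\{a(\theta)\}.
\]

\emph{Step 3: The fluctuation.}
The variables $m_i^\perp(\theta)-m_i(\theta_0)$ are bounded by $C^\tau$.
By \eqref{eq:second}, their average second moment is at most $C(\|\theta-\theta_0\|^2+\tau^{-5})$.
By Bernstein's inequality, their average deviates from its mean by more than $a(\theta)/\tau$ with probability at most
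\[
C\exp\{-cN\tau^2a(\theta)^2\}+C\exp(-N^{1/3}).
\]
At most $(C\tau j)^d$ lattice points have $(N\tau)^{1/2}a(\theta)\leq j$, so the sum of these probabilities tends to zero.
Put $S_N=N^{-1}\sum_i\{m_i(\theta_0)-\E_{\alpha_i,\theta_0}m_i(\theta_0)\}$.
Uniformly over the search region,
\begin{equation}\label{eq:expansion}
N^{-1}\sum_im_i^\perp(\theta)=S_N-J_N(\theta-\theta_0)+O(\|\theta-\theta_0\|^2)+o_p\{a(\theta)\}.
\end{equation}

By Proposition~\ref{prop:quadrature}(iii), $S_N=O_p\{(N\tau)^{-1/2}\}$.
At the lattice point nearest to $\theta_0+J_N^{-1}S_N$, the left side of \eqref{eq:expansion} is $o_p\{(N\tau)^{-1/2}\}$.
The same must hold at $\widehat\theta$.
For small $r$, the quadratic term is at most half of $\|J_N(\theta-\theta_0)\|$.
This first gives $\widehat\theta-\theta_0=O_p\{(N\tau)^{-1/2}\}$, and then
\[
J_N(\widehat\theta-\theta_0)=S_N+o_p\{(N\tau)^{-1/2}\}.
\]

\emph{Step 4: The limit.}
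Let $V_N=N\operatorname{Var}(S_N)$.
On a regular segment, the covariance of $m_i(\theta_0)$ with the score for the slope is $J_i+O(e^{-D})$, and this score has variance at most $C\tau$.
The Cauchy--Schwarz inequality and Proposition~\ref{prop:quadrature}(iii) show that the eigenvalues of $\tau V_N$ lie in $[c,C]$.
The summands are bounded and $\tau/N\to0$, so Lindeberg's theorem gives $N^{1/2}V_N^{-1/2}S_N\xrightarrow{d}\mathcal N(0,\mathsf I_d)$.

The summands of $\widehat J$ and $\widehat V$ are bounded and Lipschitz in $\theta$, and $\E_{\alpha_i,\theta_0}m_i(\theta_0)=O(e^{-D})$.
Hence $\widehat J-J_N$ and $\widehat V-V_N$ are $O_p(N^{-1/2}+e^{-D})=o_p(\tau^{-1})$.
The theorem follows because $N\tau\geq nT/2$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

We return to the original $n$ units.
As in \citet{chamberlain2010}, we offset a change in the slope by a change in the distribution of the effects.
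This requires a quantitative rank condition.
Let $L=2^T$ and $V=A\max_\Theta\|\theta\|$.
For $a\in\mathbb C^L$ and $v\in\mathbb C^T$, let $U(a,v)$ be the $L\times L$ matrix with entries $\prod_{t\in S}\Phi(a_l+v_t)$, whose rows are indexed by $S\subset\{1,\ldots,T\}$.

\begin{lemma}\label{lem:det}
There is a constant $C$ such that, with $\Lambda=e^{CT}$ and for every $\epsilon>0$, the set where $|\det U|\leq\epsilon$ occupies a fraction at most $\Lambda\epsilon^{1/\Lambda}$ of the box $\mathcal B=[-A,A]^L\times[-V,V]^T$.
\end{lemma}

\begin{proof}
We first bound the determinant from below at a distant point.
Take $v_t=-2^t$ and $a_l=-lG$, where $G=C^T$ with $C$ large.
Put $w_S=\sum_{t\in S}2^t$ and $\kappa_S(x)=|S|x^2/2+w_Sx$.
Since $|\log\Phi(-z)+z^2/2|\leq2+\log z$ for $z\geq1$,
\[
\log U_{S,l}=-\kappa_S(lG)-\tfrac12\sum_{t\in S}4^t+O\{T\log(LG)\}.
\]
Order the sets lexicographically by $(|S|,w_S)$.
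If $S$ precedes $S'$, then $\kappa_{S'}-\kappa_S$ has derivative at least one on $[G,\infty)$.
By successive exchanges, pairing the sets in increasing order with $l$ in decreasing order minimizes $\sum\kappa_S(lG)$, with a margin of at least $G$.
The corresponding term of the determinant exceeds every other term by a factor of at least $\exp[G-O\{LT\log(LG)\}]\geq2L!$.
Therefore $|\det U|\geq\exp(-e^{CT})$ at this point.

Since $|\Phi(z)|\leq Ce^{|z|^2}$, we have $|\det U|\leq\exp(e^{C'T})$ whenever all complex coordinates are at most $e^{CT}$ in modulus.
We now use Cartan's minimum modulus theorem \citep[Lecture~11]{levin1996}.
Let $F$ be analytic on $|\zeta|\leq2e$ with $|F(0)|=1$, and let $0<\eta<1$.
The theorem states that $\log|F|\geq-\log(C/\eta)\log\max|F|$ on the unit disc outside discs whose radii sum to at most $\eta$, where $C$ is absolute.
Consequently, if $|F|\leq e^b$ and $|F(0)|\geq e^{-b}$, then $|F|\geq(\eta/C)^{3b}$ on $[0,1]$ outside a set of length $2\eta$.

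Apply this to $\det U$ on the line segment from the distant point to the origin.
A fraction at least $e^{-CT}$ of this segment lies in $\mathcal B$.
Hence $|\det U|\geq\exp(-e^{CT})$ at some $z_0\in\mathcal B$, with a larger $C$.
Apply it again, with $b=e^{CT}$, on every line segment from $z_0$ to the boundary of $\mathcal B$.
In polar coordinates about $z_0$, the normalized volume has radial density $(L+T)\zeta^{L+T-1}\leq L+T$ on $[0,1]$.
Thus $|\det U|<(\eta/C)^{3b}$ on a fraction at most $2(L+T)\eta$ of $\mathcal B$, which implies the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $\theta^0,\theta^1\in\Theta$ at a distance $\rho$ to be chosen, and let $v_i^j=(X_{it}\trans\theta^j)_{t\leq T}$.
By Assumption~\ref{ass:density}, $v_i^1$ has a density bounded by $C^T$ on $[-V,V]^T$.
Put $\epsilon=CTL\,L!\,\rho$.
By Lemma~\ref{lem:det} and Fubini's theorem, we can fix $a\in[-A,A]^L$ such that, for every $i$,
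\[
\Prob\{|\det U(a,v_i^1)|\leq\epsilon\}\leq e^{CT}\rho^{1/\Lambda}.
\]
Here we have enlarged $\Lambda$, if necessary, so that $(CTL\,L!)^{1/\Lambda}$ is bounded.

Under both hypotheses, the effects are independent given the regressors and are supported on $a_1,\ldots,a_L$.
If $\alpha_i$ has probability vector $\boldsymbol p$, then $U(a,v_i^j)\boldsymbol p$ lists the moments $\E\prod_{t\in S}Y_{it}$ under $\theta^j$.
These moments determine the distribution of the outcomes of unit $i$.
Under $\theta^0$, use the uniform vector $\boldsymbol p^0$.

Under $\theta^1$, suppose first that $|\det U(a,v_i^1)|>\epsilon$, and use $\boldsymbol p^1=U(a,v_i^1)^{-1}U(a,v_i^0)\boldsymbol p^0$.
The entries of the two matrices lie in $[0,1]$ and differ by at most $CT\rho$.
Cramer's rule gives $\|\boldsymbol p^1-\boldsymbol p^0\|_\infty\leq CT\,L!\,\rho/\epsilon\leq1/L$, and the row $S=\emptyset$ shows that the entries of $\boldsymbol p^1$ sum to one.
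Thus $\boldsymbol p^1$ is a probability vector, and the outcomes of unit $i$ have the same conditional distribution under both hypotheses.
If instead $|\det U(a,v_i^1)|\leq\epsilon$, use $\boldsymbol p^0$.
By convexity, the conditional Kullback--Leibler divergence for that unit is at most $CT\rho^2$.

The divergence for the whole sample is therefore at most $e^{C'T}n\rho^{2+1/\Lambda}$.
Take $\rho=2e^{-CT}n^{-1/2+\exp(-CT)}$, with $C$ so large that $e^{-CT}\leq1/(6\Lambda)$.
The resulting power of $n$ in the divergence is not positive.
Enlarging $C$ further makes the divergence at most $1/2$ and ensures that $\Theta$ contains two points at distance $\rho$.
By Pinsker's inequality, the total variation distance is at most $1/2$.
Le Cam's two-point argument shows that every estimator has error at least $\rho/2$ with probability at least $1/4$ under one of the two hypotheses.
\end{proof}

\end{document}
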